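\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lt}{lt}

\begin{document}
\title{On Pro-$p$ Identities of $d\times d$ Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Delta$ be a commutative profinite ring. By work of Zubkov, of Ben-Ezra and Zelmanov, and of Lubotzky and Shusterman, the pro-$p$ subgroups of $GL_2(\Delta)$ satisfy a pro-$p$ identity.

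We prove this for $GL_d(\Delta)$, for every $d$ and every prime $p$, with no restriction on the characteristic. Thus a non-abelian free pro-$p$ group has no faithful continuous representation over a commutative profinite ring. Moreover, the identity depends on $d$ alone: one element of the pronilpotent completion of the discrete free group serves for all primes. The proof combines an induction on Krull dimension with the absorption of traces by Capelli polynomials.
\end{abstract}

\tableofcontents

\section{Introduction}

The free group $F=\langle X,Y\rangle$ has a faithful representation by $2\times2$ integer matrices, so no non-trivial word vanishes on all linear groups of a given degree $d\geq2$. For its pro-$p$ completion $\hat F_p$, the opposite has long been expected. The following is Problem 14.42 in \cite{KN}; see also \cite[Conjecture 3.8]{LShalev} and \cite[Problem 1.1]{BZ}.

\begin{problem}\label{prob}
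Is there a continuous embedding of a non-abelian free pro-$p$ group in $GL_d(\Delta)$, for some $d$ and some commutative profinite ring $\Delta$?
\end{problem}

A \underline{pro-$p$ identity} of a pro-$p$ group $H$ is an element $1\neq w\in\hat F_p$ killed by all continuous homomorphisms $\hat F_p\to H$. A group that has one contains no closed copy of $\hat F_p$. The earlier results on Problem \ref{prob} are as follows.
\begin{itemize}
\item Zubkov \cite{Zu} constructed a pro-$p$ identity for $d=2$ and $p\neq2$.
\item Barnea and Larsen \cite{BL}, using Pink's work \cite{Pi}, excluded continuous embeddings over local fields in every degree.
\item Zelmanov announced a negative answer when $p$ is large compared with $d$ \cite{Ze05,Ze16}.
\item Ben-Ezra and Zelmanov \cite{BZ} constructed an identity for $d=p=2$ and $\operatorname{char}(\Delta)=2$.
\item Lubotzky and Shusterman \cite{LS} recently completed the case $d=2$. Their identity is explicit and independent of $p$, and in this degree they also exclude discontinuous embeddings. They announce a forthcoming proof that for each $d$ and each $p$ there is a pro-$p$ identity. That proof is not included in \cite{LS}, and we have not seen it.
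\end{itemize}

Let $F=F_1,F_2,\dots$ be the lower central series of $F$, and let
\[
\Ft=\varprojlim F/F_k
\]
be the pronilpotent completion. An element of $\Ft$ can be evaluated on any two elements of a nilpotent group. Since each $F/F_k$ is residually a finite $p$-group, $\Ft$ embeds in $\hat F_p$ for every $p$. Our main result is the following.

\begin{thm}\label{thm:main}
For every $d\geq1$ there is an element $1\neq w\in\Ft$ that vanishes on every nilpotent subgroup of $GL_d(\Delta)$, for every commutative ring $\Delta$.

In particular, for every prime $p$ and every commutative profinite ring $\Delta$, this same $w$ is a pro-$p$ identity of all the closed pro-$p$ subgroups of $GL_d(\Delta)$.
\end{thm}

\begin{cor}\label{cor:main}
Problem \ref{prob} has a negative answer for all $d$ and all $p$.
\end{cor}

Corollary \ref{cor:main} corresponds to the statement announced in \cite{LS}. Theorem \ref{thm:main} asks for more, since identities chosen separately for each prime need not come from an element of $\Ft$. Our $w$ has a single Magnus expansion with integer coefficients, and so, for instance, its depth in the lower central series does not depend on $p$.

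The proof runs as follows. Suppose that $\Ft$ is represented faithfully over a completion of a finitely generated ring $R$ of least possible dimension. By minimality, the congruence subgroup modulo any $0\neq c\in R$ is non-trivial. The Amitsur--Levitzki identity gives a commutator operator that doubles the $c$-adic level of an element, while adding only a constant to its depth in the lower central series. On the other hand, we show that for a suitable $c$ the level is bounded by a linear function of the depth. These two facts are incompatible.

Several ingredients are borrowed. Generic matrices and the successive cancellation of leading terms come from \cite{Zu}. From \cite{BZ} we take the idea of following the commutator with a fixed element, and of multiplying its leading term by traces inside a Noetherian module. The absorption of traces by alternating polynomials is due to Razmyslov \cite{Ra}. The passage to a simple algebraic group, and the treatment of short and long roots in characteristics $2$ and $3$, are in the spirit of \cite{BL,Pi}.

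In \S\ref{sec:setting} we adapt Zubkov's setting to $\Ft$ and reduce Theorem \ref{thm:main} to a statement suited to induction. That statement is proved in \S\ref{sec:proof}. Some consequences, and the questions that we leave open, appear in \S\ref{sec:remarks}.

Rings are associative and have an identity. A module or an algebra is called finite if it is finitely generated as a module. We write $[g,h]=ghg^{-1}h^{-1}$ in a group and $\ad(a)b=ab-ba$ in a ring.

\section{Zubkov's approach over the integers}\label{sec:setting}

\subsection{The minimal component}

Let $\ff$ be the augmentation ideal of $\Z F$, with $\ff^0=\Z F$, and put $x=X-1$, $y=Y-1$. Then
\[
\Omega=\varprojlim\Z F/\ff^k=\Z\langle\langle x,y\rangle\rangle
\]
is the ring of power series in two non-commuting variables. By the theory of Magnus \cite[Chapter 5]{MKS}, $\Ft$ is the closure of $F$ in $\Omega^\times$. For $1\neq g\in\Ft$, let $\min(g)$ be the lowest non-zero homogeneous component of $g-1$, and let $\deg(g)$ be its degree. Put $\deg(1)=\infty$.

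The element $\min(g)$ is a Lie polynomial. Commuting elements of a free Lie algebra over $\mathbb{Q}$ are proportional, so for $g,h\neq1$ we have
\begin{equation}\label{eq:deg}
\deg(g)\neq\deg(h)\quad\Longrightarrow\quad\deg([g,h])=\deg(g)+\deg(h).
\end{equation}

\begin{lem}\label{lem:free}
\begin{enumerate}
\item A finite intersection of non-trivial normal subgroups of $\Ft$ is not solvable.
\item If $g,h\in F$ do not commute, the continuous endomorphism of $\Ft$ given by $X\mapsto g$, $Y\mapsto h$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{eq:deg}), a non-trivial normal subgroup has elements of arbitrarily large finite degree. Hence any two such subgroups satisfy $1\neq[N,N']\subseteq N\cap N'$, and Part 1 follows.

Closed subgroups of $\hat F_p$ are free pro-$p$, so $g,h$ generate a free pro-$p$ group of rank two. As $\hat F_p$ is Hopfian, the endomorphism in Part 2 is injective on $\hat F_p$, and therefore on $\Ft$.
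\end{proof}

\subsection{The Universal Representation}

\begin{defn}
An \underline{adic representation} $(R,I,A,\rho)$ consists of a finitely generated commutative ring $R$, an ideal $I\subseteq R$, a finite $R$-algebra $A$, and a homomorphism $\rho:F\to A^\times$ such that $\rho(\ff^k)\subseteq IA$ for some $k$.

We write $\hat R,\hat A$ for the $I$-adic completions. Then $\rho$ extends to a continuous ring homomorphism $\hat\rho:\Omega\to\hat A$. The representation is \underline{strongly faithful} if $\hat\rho$ is injective on $\Ft$.
\end{defn}

We use the standard properties of Noetherian completions freely. Completion is exact on finite $R$-modules, $\hat R$ is Noetherian and flat over $R$, and submodules of finite $\hat R$-modules are closed. By the Artin--Rees lemma, we may replace $A$ by an $R$-subalgebra containing $\rho(F)$, or by a larger finite $R$-algebra, without changing $\ker\hat\rho$.

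\begin{thm}\label{thm:adic}
No adic representation is strongly faithful.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:adic}]
Let $x_*=(x_{ij})$ and $y_*=(y_{ij})$ be generic $d\times d$ matrices. Take
\[
R=\Z[x_{ij},y_{ij},\det(1+x_*)^{-1},\det(1+y_*)^{-1}],\quad I=(x_{ij},y_{ij}),\quad A=M_d(R),
\]
and $\rho(X)=1+x_*$, $\rho(Y)=1+y_*$. The completion
\[
\pi_d:\Ft\to GL_d(\Z[[x_{ij},y_{ij}]])
\]
is the integral form of Zubkov's universal representation. By Theorem \ref{thm:adic} there is $1\neq w\in\ker\pi_d$. Write $w=1+\sum_{k\geq1}w_k$ with $w_k$ homogeneous of degree $k$. Then $w_k(x_*,y_*)=0$, so each $w_k$ is a polynomial identity of $M_d(\Delta)$ for every commutative ring $\Delta$.

Let $H=\langle g,h\rangle\subseteq GL_d(\Delta)$ be nilpotent. We show that $w(g,h)=1$ (compare \cite[Proposition 9]{LS}). We may assume that $\Delta$ is finitely generated, hence residually finite, and therefore that it is finite and local. As $H$ is then the product of its Sylow subgroups, we may assume that it is a $p$-group.

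If $p^a=0$ in $\Delta$, then $g-1$ and $h-1$ generate a nilpotent ring without identity, because the augmentation ideal of $(\Z/p^a)H$ is nilpotent. Hence
\[
w(g,h)=1+\sum_kw_k(g-1,h-1)=1.
\]
Otherwise $H$ embeds in $GL_d$ of a field of characteristic different from $p$, so it has a faithful representation of degree $d$ in characteristic zero. It then embeds in $GL_d(\mathcal O)$, where $\mathcal O$ is the ring of integers of a finite extension of $\mathbb{Q}_p$, and thus in $GL_d(\mathcal O/p^a)$ for large $a$. The previous case applies.

The assertion about profinite rings follows by passing to finite quotients.
\end{proof}

\subsection{Commutator operators}

For $g\in\Ft$ and a monomial $\mu$ in $x,y$, define $\varphi_\mu(g)$ recursively by
\[
\varphi_1(g)=g,\qquad\varphi_{x\mu}(g)=[X,\varphi_\mu(g)],\qquad\varphi_{y\mu}(g)=[Y,\varphi_\mu(g)].
\]
Fix an ordering of the monomials by non-decreasing length. For $\beta=\sum n_\mu\mu\in\Omega$ put
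\[
\varphi_\beta(g)=\prod_\mu\varphi_\mu(g)^{n_\mu}.
\]
The product converges in $\Ft$, and $\deg(\varphi_\beta(g))\geq\deg(g)$.

Given an adic representation, let $F$ act on $\hat A$ by $g*a=\rho(g)a\rho(g)^{-1}$, and extend linearly to $\Z F$. We have $\ff^k*a\subseteq\sum_{i+j=k}\rho(\ff^i)a\rho(\ff^j)$, so the action extends continuously to $\Omega$. The same holds for any $\hat A$-bimodule that is finite and central over $\hat R$.

\begin{lem}\label{lem:linear}
Let $J$ be a two sided ideal of $\hat A$, and let $\hat\rho(g)=1+a$ with $a\in J$. Then for every $\beta\in\Omega$,
\[
\hat\rho(\varphi_\beta(g))\in1+\beta*a+J^2\subseteq1+J.
\]
\end{lem}

\begin{proof}
The map $1+a\mapsto a+J^2$ is an $F$-equivariant homomorphism from the group of units in $1+J$ to $J/J^2$. This proves the formula when $\beta$ is a polynomial. The general case follows because $J$ and $J^2$ are closed.
\end{proof}

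For $a\in\Z\langle x,y\rangle$, let $a'$ be the sum of the terms of $a$ that begin with $x^2$. Call $1\neq g\in\Ft$ \underline{good} if $\min(g)'\neq0$. Put
\[
\ell_i=\ad(y)^ix,\qquad\beta_m=\sum_{\pi\in S_m}\sgn(\pi)\,\ell_{\pi(1)}\cdots\ell_{\pi(m)}.
\]
The summands have the distinct lexicographically leading monomials $xy^{\pi(1)}\cdots xy^{\pi(m)}$. So $\beta_m$ is a non-zero homogeneous polynomial.

\begin{lem}\label{lem:good}
Every non-trivial normal subgroup of $\Ft$ contains a good element. If $g$ is good, then so is $\varphi_{\beta_m}(g)$, and
\[
\deg(\varphi_{\beta_m}(g))=\deg(g)+\deg(\beta_m).
\]
\end{lem}

\begin{proof}
Let $a\neq0$ be homogeneous of degree at least $2$. If no term of $a$ begins with $x$, then some term of $\ad(x)a$ does. If some term of $a$ begins with $x$ and $a'=0$, then $(\ad(x)a)'\neq0$. So if $2\leq\deg(g)<\infty$, one of $g$, $[X,g]$, $[X,[X,g]]$ is good. This gives the first assertion.

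Now let $g$ be good and $a=\min(g)$. Up to terms of degree greater than $\deg(g)+\deg(\beta_m)$,
\[
\varphi_{\beta_m}(g)=1+b,\qquad b=\sum_\pi\sgn(\pi)\ad(\ell_{\pi(1)})\cdots\ad(\ell_{\pi(m)})a.
\]
Each $\ell_i$ has degree at least $2$ and $\ell_i'=0$, so $(\ad(\ell_i)e)'=-e'\ell_i$ for homogeneous $e$ of degree at least $2$. Hence $b'=\pm a'\beta_m\neq0$.
\end{proof}

\section{The case of an arbitrary adic representation}\label{sec:proof}

\subsection{Bounded representations}

We recall a standard fact about a finite algebra $A$ over a commutative Noetherian ring $R$.
\begin{itemize}
\item[$(\star)$] There are prime ideals $Q_1,\dots,Q_s$ of $A$ with product zero. Each $A/Q_i$ embeds, as an $R$-algebra, in a matrix algebra over a finite extension of $\Frac(R_i)$, where the domain $R_i$ is the image of $R$ in $A/Q_i$.
\end{itemize}
Indeed, $A$ is Noetherian, and $A/Q_i$ embeds in $\Frac(R_i)\otimes A/Q_i$, which is prime and finite dimensional, hence simple.

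Let $R$ be a finitely generated normal domain with fraction field $K$. Call $\rho:F\to GL_n(K)$ \underline{bounded} if the entries of all the $\rho(g)$ have a common denominator. Equivalently, the $R$-span $A_\rho$ of $\rho(F)$ is a finite $R$-algebra. The characteristic polynomials of the $\rho(g)$ then lie in $R[t]$. We use the following notation:
\begin{itemize}
\item $T_\rho$ is the subring of $R$ generated by the non-leading coefficients of the polynomials $\det(t-(\rho(g)-1))^n$, for $g\in F$.
\item $\ft_\rho$ is the ideal of $T_\rho$ generated by the same coefficients.
\item $I_\rho=\sqrt{\ft_\rho R}$.
\end{itemize}
Thus a prime $P$ contains $I_\rho$ if and only if all eigenvalues of all the $\rho(g)$ are congruent to $1$ modulo a prime above $P$ in the integral closure of $R$ in $\bar K$.

\begin{lem}\label{lem:bounded}
For bounded $\rho$, the tuple $(R,I,A_\rho,\rho)$ is an adic representation if and only if $I_\rho\subseteq\sqrt I$.
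\end{lem}

\begin{proof}
If $(\rho(g)-1)^k\in IA_\rho$, then by the determinant trick this element satisfies a monic polynomial whose other coefficients lie in $I$. So the eigenvalues of $\rho(g)$ are congruent to $1$ modulo every prime containing $I$.

Conversely, if $I_\rho\subseteq\sqrt I$, then by Cayley--Hamilton each $\rho(g)-1$ is nilpotent in $A_\rho/IA_\rho$. Apply $(\star)$ to this algebra. By Kolchin's theorem on unipotent groups, the image of $\ff$ is nilpotent modulo each $Q_i$. Hence it is nilpotent.
\end{proof}

We call a bounded $\rho$ strongly faithful if $(R,I_\rho,A_\rho,\rho)$ is. It suffices that $(R,I,A_\rho,\rho)$ be strongly faithful for some $I$, since the $I_\rho$-adic completion maps to the $I$-adic one. By flatness,
\[
\hat R\subseteq\hat K:=K\otimes_R\hat R\qquad\text{and}\qquad\hat A_\rho\subseteq M_n(\hat K).
\]
The ring $\hat K$ need not be a field.

Two operations will be used repeatedly. First, we may replace $K$ by a finite extension and $R$ by its integral closure there, which is a finite $R$-module. This preserves $\dim R$, boundedness and strong faithfulness. So does conjugation in $GL_n(K)$.

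Second, let $\G$ be the Zariski closure of $\rho(F)$, and let $\sigma$ be a rational representation of $\G$ over $K$. The entries of $\sigma\rho(g)$ are fixed polynomials in those of $\rho(g^{\pm1})$, so $\sigma\rho$ is bounded. Its eigenvalues are products of eigenvalues of $\rho(g^{\pm1})$, so $I_{\sigma\rho}\subseteq I_\rho$. By continuity, $\hat\rho(\Ft)\subseteq\G(\hat K)$, and the $I_\rho$-adic extension of $\sigma\rho$ to $\Ft$ is $\sigma\hat\rho$.

\subsection{Reduction of Theorem \ref{thm:adic}}

For the rest of \S\ref{sec:proof} we suppose that Theorem \ref{thm:adic} fails. Let $\delta$ be the least Krull dimension of a ring $R$ in a strongly faithful adic representation.

\begin{prop}\label{prop:reduction}
There are a finitely generated normal domain $R$ with fraction field $K$, a split simple adjoint group $\G\subseteq GL_n$ with a split maximal torus $\mathbf T$, both defined over the prime field, and a bounded strongly faithful $\rho:F\to\G(K)$, with the following properties.
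\begin{enumerate}
\item The group $\rho(F)$ is Zariski dense in $\G$. There is $z\in F$ with $\rho(z)\in\mathbf T(K)$ and $\alpha(\rho(z))\neq1$ for every root $\alpha$.
\item For every non-trivial rational representation $\sigma$ of $\G$ over $K$, the ring $T_{\sigma\rho}$ is finitely generated, $R$ is finite over it, and $I_{\sigma\rho}=I_\rho$.
\item For every $0\neq c\in R$, the normal subgroup $\{g\in\Ft:\hat\rho(g)\in1+c\hat A_\rho\}$ is non-trivial.
\end{enumerate}
\end{prop}

\begin{proof}
\underline{Step 1.} Start with a strongly faithful $(R,I,A,\rho)$ with $\dim R=\delta$, and take the $Q_i$ from $(\star)$. The ideal $\bigcap Q_i\hat A$ is nilpotent. So the kernels of the maps $\Ft\to(\hat A/Q_i\hat A)^\times$ have nilpotent intersection, and one of them is trivial by Lemma \ref{lem:free}. By $(\star)$ we obtain a bounded strongly faithful representation over a normal domain of dimension at most $\delta$. We call these $\rho$ and $R$ again.

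\underline{Step 2.} Among the free subgroups of rank two in $F$, choose one whose image has minimal Zariski closure $\G$. By Lemma \ref{lem:free} we may replace $F$ by this subgroup. Then $\G$ is connected, as suitable powers of the two generators lie in its identity component.

Extend $K$ so that the radical of $\G$ and the simple factors $\G_i$ of its adjoint semisimple quotient are defined over $K$. The kernel of $\G(\hat K)\to\prod\G_i(\hat K)$ is solvable, because its commutator subgroup consists of points of the radical. By Lemma \ref{lem:free}, $\Ft$ embeds in some $\G_i(\hat K)$, so we may assume that $\G$ is simple.

In the same way, the kernels of $\Ft$ on the composition factors of $\rho$ have nilpotent intersection, so one of these factors is strongly faithful. We may therefore assume that $\rho$ is absolutely irreducible, with connected almost simple Zariski closure.

\underline{Step 3.} We shrink $R$. Shirshov's theorem \cite[\S4.2]{Ro} says that a finitely generated algebra over a commutative ring, satisfying the standard identity of degree $2n$, is finite if all words of length at most $2n$ in the generators are integral. Hence there is a subring $T\subseteq R$, generated by finitely many coefficients of characteristic polynomials of elements of $\rho(F)$, such that the $T$-span of $\rho(F)$ is finite over $T$.

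The $\Frac(T)$-span of $\rho(F)$ is finite dimensional. It spans $M_n(K)$ over $K$, so it is prime, hence simple, and it is a form of $M_n(K)$ over its center. Extend $K$ so that it contains a splitting field $K_0$ that is finite over $\Frac(T)$. After a conjugation we have $\rho(F)\subseteq GL_n(K_0)$, and $\rho$ is bounded over the integral closure $R_0\subseteq R$ of $T$ in $K_0$.

The completion over $R_0$ maps to the completion over $R$, so $\rho$ is strongly faithful over $R_0$. The dimension of a finitely generated domain is its transcendence degree, increased by one in characteristic zero. Thus $\dim R_0\leq\dim R$. Replacing $R$ by $R_0$, we may assume that $R$ is integral over a ring generated by coefficients of characteristic polynomials of the $\rho(g)$.

\underline{Step 4.} Let $\sigma$ be a non-trivial representation of the Zariski closure. Its weights generate a subgroup of finite index in the character lattice. So a fixed power of each eigenvalue of $\rho(g)$ is a product of eigenvalues of $\sigma\rho(g^{\pm1})$, and these are integral over $T_{\sigma\rho}$. Therefore $R$ is integral, hence finite, over $T_{\sigma\rho}$. By the Artin--Tate lemma, $T_{\sigma\rho}$ is finitely generated. This remains valid after finite extensions of $K$.

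Now compose $\rho$ with the map onto the adjoint group, which we call $\G$ from here on. The kernel is central, so strong faithfulness is preserved. By density some $\rho(z)$ is regular semisimple. Extending $K$ and conjugating, we obtain the required form of $\G$, and Part 1.

The abstract group $\G(\bar K)$ is simple, so a non-trivial representation $\sigma$ of $\G$ is injective on $\mathbf T(\bar K)$. Hence its weights generate the character lattice if $\operatorname{char}K=0$, and a subgroup of $p$-power index if $\operatorname{char}K=p$. The description of $I_\rho$ by eigenvalues now gives $I_{\sigma\rho}=I_\rho$, which completes Part 2.

Finally, Part 3 is trivial if $c$ is a unit. Otherwise $\dim R/cR<\delta$, so the adic representation in $A_\rho/cA_\rho$ is not strongly faithful.
\end{proof}

We fix the data of Proposition \ref{prop:reduction}, and write $A=A_\rho$ and $I=I_\rho$. Note that $I\neq0$, since $\rho(z)$ is not unipotent. For a representation $\sigma$ of $\G$, we also write $\sigma$ for the linear extension of $\sigma\rho$ to $\Z F$.

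\subsection{Proof of Theorem \ref{thm:adic}}

The theorem follows from the next proposition, which is proved in \S\ref{subsec:last}.

\begin{prop}\label{prop:key}
There are $0\neq c\in R$ and a constant $\kappa$ such that, for all $g\in\Ft$ and $j\geq1$,
\[
\hat\rho(g)\in1+c^{2j}\hat A\quad\Longrightarrow\quad\deg([g,z])\geq j-\kappa.
\]
\end{prop}

Assume this for now. By Proposition \ref{prop:reduction} and Lemma \ref{lem:good}, there is a good element $g_0$ with $\hat\rho(g_0)\in1+c\hat A$. Let $\beta=\beta_{2n^2}$, and define $g_{i+1}=\varphi_\beta(g_i)$.

Under $*$, the $\ell_i$ act as linear operators on the $n^2$-dimensional space $M_n(K)$. By the Amitsur--Levitzki theorem, $\beta$ acts as zero on this space, and hence on $\hat A$. Lemma \ref{lem:linear} then gives, by induction,
\[
\hat\rho(g_i)\in1+c^{2^i}\hat A.
\]
For all large $i$, Lemma \ref{lem:good}, equation (\ref{eq:deg}) and Proposition \ref{prop:key} yield
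\[
\deg(g_0)+i\deg(\beta)+\deg(z)=\deg([g_i,z])\geq2^{i-1}-\kappa.
\]
This is impossible. So it only remains to prove Proposition \ref{prop:key}.

\subsection{Preparations for the proof of Proposition \ref{prop:key}}

We need many elements of $\Z F$ that act as scalars on the root spaces of $\G$. They are supplied by the following filtered form of Razmyslov's argument.

\begin{lem}\label{lem:conductor}
Let $\sigma:\G\to GL_m$ be non-trivial and absolutely irreducible. Put $T=T_{\sigma\rho}$, $\ft=\ft_{\sigma\rho}$, $B=\sigma(\Z F)$ and $D=\Frac(T)B$.
\begin{enumerate}
\item The algebra $D$ is simple, its center $E$ is a subfield of $K$, and $D\otimes_EK=M_m(K)$.
\item For every finite $T$-submodule $\Lambda\subseteq D$ there is $0\neq e\in T$ such that $e\,\ft^k\Lambda\subseteq\sigma(\ff^k)$ for all $k\geq0$.
\item Every non-zero ideal of $B$ contains a non-zero element of $T$.
\end{enumerate}
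\end{lem}

\begin{proof}
The algebra $D$ is finite dimensional over $\Frac(T)$ and spans $M_m(K)$ over $K$. So it is prime, its center consists of scalars, and Part 1 follows.

Put $N=m^2$ and consider the Capelli polynomial
\[
C(a_1,\dots,a_N;b_0,\dots,b_N)=\sum_{\pi\in S_N}\sgn(\pi)\,b_0a_{\pi(1)}b_1\cdots a_{\pi(N)}b_N.
\]
Let $C_k$ be the additive span of its values with $b_i\in B$ and $a_i\in\sigma(\ff^{k_i})$, where $\sum k_i\geq k$. Then $C_k\subseteq\sigma(\ff^k)$. Since $C$ is multilinear and is not an identity of $M_m(K)$ \cite[\S1.4]{Ro}, $C_0$ is a non-zero ideal of $B$.

Let $a=\sigma(g)-1$ with $g\in F$. Left multiplication by $t-a$ on the $N$-dimensional space of matrices has determinant $\det(t-a)^m$. As $C$ is alternating in the $a_i$,
\[
C((t-a)a_1,\dots,(t-a)a_N;b_0,\dots,b_N)=\det(t-a)^m\,C(a_1,\dots,a_N;b_0,\dots,b_N).
\]
Comparing coefficients of powers of $t$, we see that each non-leading coefficient of $\det(t-a)^m$ maps $C_k$ into $C_{k+1}$. So the $C_k$ are $T$-modules and $\ft^kC_0\subseteq C_k$. Now $\Frac(T)C_0$ is a non-zero ideal of $D$, so it equals $D$. Hence $e\Lambda\subseteq C_0$ for some $0\neq e\in T$, and Part 2 follows.

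If $J\neq0$ is an ideal of $B$, then $\Frac(T)J=D$, so $TJ$ contains some $0\neq e'\in T$. By Part 2, $eT\subseteq B$ for some $0\neq e\in T$. Then $ee'\in J$.
\end{proof}

Let $\mathfrak g=\mathfrak h\oplus\bigoplus_{\alpha\in\Phi}\mathfrak g_\alpha\subseteq M_n(K)$ be the root decomposition of the Lie algebra of $\G$. We say that $\G$ is \underline{special} if $\operatorname{char}K=2$ and $\G$ has type $B_l$, $C_l$ ($l\geq2$) or $F_4$, or if $\operatorname{char}K=3$ and $\G$ has type $G_2$. In that case put $p=\operatorname{char}K$, and let $\Phi_1$ and $\Phi_2$ be the sets of short and long roots respectively. Otherwise put $\Phi_1=\Phi$ and $\Phi_2=\emptyset$. Let $W_i=\bigoplus_{\alpha\in\Phi_i}\mathfrak g_\alpha$.

We use the following known facts; see \cite{Hi}, \cite[\S1]{Pi} and \cite[\S\S10--11]{St}.
\begin{itemize}
\item[(G1)] The $\G$-module $\mathfrak g$ has one non-trivial composition factor $\sigma_i$ for each non-empty $\Phi_i$. It is absolutely irreducible and defined over the prime field. Its non-zero weights are the elements of $\Phi_i$, each with multiplicity one. There is a submodule $\mathfrak n$ with $W_1\subseteq\mathfrak n\subseteq W_1\oplus\mathfrak h$.
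\item[(G2)] If $\G$ is special of type $B_2$, $F_4$ or $G_2$, there is an isogeny $\psi:\G\to\G$ over $\mathbb{F}_p$ whose square is the Frobenius map, and which pulls the short roots back to the long roots. In particular $\sigma_1\psi\cong\sigma_2$.
\end{itemize}

\begin{lem}\label{lem:rigid}
Let $\G$ be special, and let $\rho',\rho'':F\to\G(\bar K)$ have Zariski dense images. If $\sigma_i\rho'$ and $\sigma_i\rho''$ have the same traces for one value of $i$, then $\rho'$ and $\rho''$ are conjugate in $\G(\bar K)$.
\end{lem}

\begin{proof}
Irreducible representations over $\bar K$ with the same traces are equivalent. By density, a matrix conjugating $\sigma_i\rho'$ to $\sigma_i\rho''$ normalizes $\sigma_i(\G)$. This is a simple algebraic group with two root lengths, so its automorphisms as an algebraic group are inner. Since $\sigma_i$ is injective on $\G(\bar K)$, the lemma follows.
\end{proof}

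\begin{defn}
An element $\beta\in\Z F$ \underline{realizes} a pair $(s_1,s_2)\in R\times R$ if
\begin{equation}\label{eq:realize}
\begin{aligned}
(1-z)\beta*a&=s_1a&&\text{for all }a\in W_1,\\
(1-z)\beta*a&\in s_2a+W_1&&\text{for all }a\in W_2.
\end{aligned}
\end{equation}
\end{defn}

In the special case the two scalars cannot always be prescribed independently. The next proposition keeps the second one between the first and its square, which is enough for our purpose.

\begin{prop}\label{prop:scalars}
There are a Noetherian subring $S\subseteq R\times R$ and an ideal $\fs\subseteq S$ with the following properties.
\begin{enumerate}
\item The ring $R\times R$ is finite over $S$, and the radical of $\fs(R\times R)$ is $I\times I$.
\item For every $0\neq b\in R$ there are non-zero $u,v\in bR$ with $\sqrt{uR}=\sqrt{vR}$, such that $(c_1,c_2)=(uv,u^2v)$ lies in $S$, and for all $k\geq0$ every element of $(c_1,c_2)\fs^k$ is realized by an element of $\ff^k$.
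\end{enumerate}
\end{prop}

\begin{proof}
Let $T_i,\ft_i,B_i,D_i,E_i$ be the objects attached to $\sigma_i$ in Lemma \ref{lem:conductor}. Put $O_i=R\cap E_i$, which is the integral closure of $T_i$ in $E_i$. As $R$ is finite over $T_i$, so is $O_i$, and every non-zero element of $R$ divides a non-zero element of $T_i$. For elements of $O_i$, divisibility in $R$ is the same as divisibility in $O_i$.

The characteristic polynomial of $\sigma_i(z)$ lies in $E_i[t]$. Removing the factors $t-1$ from it leaves
\[
\chi_i(t)=\prod_{\alpha\in\Phi_i}(t-\alpha(\rho(z)))\in E_i[t].
\]
Let $f_i\in E_i[t]$ be the inverse of $1-t$ modulo $\chi_i$, of least degree, and put $\xi_i=f_i(\sigma_i(z))\in D_i$. Then $(1-\sigma_i(z))\xi_i$ is the identity on the weight spaces of $\sigma_i$ of non-zero weight. We also have $(1-z)*\mathfrak g=W_1\oplus W_2$ and $(1-z)*\mathfrak n=W_1$. So (G1) gives
\begin{equation}\label{eq:criterion}
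\sigma_i(\beta)=s_i\xi_i\ \text{ whenever }\Phi_i\neq\emptyset\quad\Longrightarrow\quad\beta\text{ realizes }(s_1,s_2).
\end{equation}
By Lemma \ref{lem:conductor}, there are $0\neq e_i\in T_i$ with
\begin{equation}\label{eq:ei}
e_i\,\ft_i^kO_i\,\xi_i\subseteq\sigma_i(\ff^k)\qquad(k\geq0).
\end{equation}
In each of the cases below, Part 1 is immediate from Part 2 of Proposition \ref{prop:reduction}.

\medskip
\underline{Case 1:} $\G$ is not special. Take $S=O_1\times R$ and $\fs=\ft_1O_1\times I$, and let $u=v$ be a non-zero element of $T_1\cap be_1R$. Part 2 follows from (\ref{eq:criterion}) and (\ref{eq:ei}).

\medskip
From now on $\G$ is special. We first observe that
\begin{equation}\label{eq:insep}
\text{each element of }T_i\text{ has a power in }O_{3-i}.
\end{equation}
Indeed, let $\tau$ be an automorphism of $\bar K$ over $E_{3-i}$, acting on matrices entrywise. By Lemma \ref{lem:rigid}, $\tau\rho$ is conjugate to $\rho$, so $\tau$ fixes $T_i$ pointwise. Hence the elements of $T_i$ are purely inseparable over $E_{3-i}$. Let $N_i$ be the kernel of $\sigma_i:\Z F\to B_i$.

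\medskip
\underline{Case 2:} neither of $N_1,N_2$ contains the other. By Part 3 of Lemma \ref{lem:conductor}, there are $\eta_i\in N_{3-i}$ such that $e_i'=\sigma_i(\eta_i)$ is a non-zero element of $T_i$. Take $S=O_1\times O_2$ and $\fs=\ft_1O_1\times\ft_2O_2$. By (\ref{eq:insep}) we can choose a non-zero $u=v\in O_1\cap O_2$ divisible by $be_1e_2e_1'e_2'$.

Given $(s_1,s_2)\in\fs^k$, equation (\ref{eq:ei}) provides $\gamma_i\in\ff^k$ with $\sigma_i(\gamma_i)=(c_is_i/e_i')\xi_i$. Then $\eta_1\gamma_1+\eta_2\gamma_2\in\ff^k$ realizes $(c_1s_1,c_2s_2)$.

\medskip
\underline{Case 3:} $N_i\subseteq N_j$, where $\{i,j\}=\{1,2\}$. We claim that $N_i=N_j$. If not, then by Lemma \ref{lem:conductor} the ideal $\sigma_i(N_j)$ contains $e\Lambda$ for some $0\neq e\in T_i$, where $\Lambda$ is the finite $T_i$-algebra $T_iB_i$. So $B_j$ is a quotient of a subalgebra of $\Lambda/e\Lambda$. Its Gelfand--Kirillov dimension over $\mathbb{F}_p$ is therefore at most $\dim T_i/eT_i<\dim R$. But $B_j$ contains a non-zero ideal of $T_j$, and hence $\dim R$ algebraically independent central elements. This contradiction proves the claim.

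Thus $\sigma_1(\beta)\mapsto\sigma_2(\beta)$ is an isomorphism $B_1\to B_2$. By Lemma \ref{lem:conductor}, $D_i$ is obtained from $B_i$ by inverting the non-zero central elements, so we get an isomorphism $\theta:D_1\to D_2$. It respects reduced characteristic polynomials. Hence it carries $E_1,T_1,\ft_1,O_1,\chi_1,\xi_1$ to $E_2,T_2,\ft_2,O_2,\chi_2,\xi_2$. Take
\[
S=\{(s,\theta(s)):s\in O_1\},\qquad\fs=\{(s,\theta(s)):s\in\ft_1O_1\}.
\]
By (\ref{eq:criterion}) and (\ref{eq:ei}), every element of $(e_1,\theta(e_1))\fs^k$ is realized by an element of $\ff^k$. It remains to find $u$ and $v$.

Comparing the degrees of $\chi_1$ and $\chi_2$ gives $|\Phi_1|=|\Phi_2|$. So $\G$ has type $B_2$, $F_4$ or $G_2$, and (G2) applies. Extend $\theta:E_1\to E_2$ to an automorphism $\tau$ of $\bar K$. The representations $\sigma_1\tau\rho$, $\sigma_2\rho$ and $\sigma_1\psi\rho$ have the same traces, so $\tau\rho$ is conjugate to $\psi\rho$ by Lemma \ref{lem:rigid}. As $\psi$ is defined over $\mathbb{F}_p$, it commutes with $\tau$. Hence $\tau^2\rho$ is conjugate to $\psi^2\rho$, and so
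\[
\tau^2(a)=a^p\qquad\text{for all }a\in T_1.
\]
Choose $0\neq a\in T_1\cap be_1R$. By (\ref{eq:insep}), after replacing $a$ by a power we may assume that $\tilde a=\theta(a)$ lies in $O_1$. Then $\theta(\tilde a)=a^p$. Put
\[
u=a^{3p-5}\tilde a^{2},\qquad v=a^{10-3p}\tilde a.
\]
All the exponents are positive, since $p\in\{2,3\}$. So $u,v\in bR$ and $\sqrt{uR}=\sqrt{vR}$. Finally,
\[
c_1=uv=a^5\tilde a^3\in e_1O_1,\qquad c_2=u^2v=a^{3p}\tilde a^5=\theta(c_1).
\]
Thus $(c_1,c_2)\in(e_1,\theta(e_1))S$, and Part 2 holds.
\end{proof}

The last preparation says that commutators with $z$ lie in $W_1\oplus W_2$ to first order. Choose a complement $W_3$ to $W_1\oplus W_2$ in $M_n(K)$, and for $g\in\Ft$ put
\[
\partial(g)=\hat\rho([g,z])-1\in M_n(\hat K).
\]

\begin{lem}\label{lem:tangent}
There is a polynomial map $q:M_n(K)\to W_3$, with no constant or linear terms, such that the $W_3$-component of $\partial(g)$ is $q(\partial(g))$ for every $g\in\Ft$.
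\end{lem}

\begin{proof}
The set $\mathbf C=\{[g,\rho(z)]:g\in\G(\bar K)\}$ is a translate of a regular semisimple conjugacy class. So it is a smooth variety of dimension $|\Phi|$. Its tangent space at $1$ contains $(1-z)*\mathfrak g=W_1\oplus W_2$, and therefore is spanned by it.

The coordinates of the projection to $W_3$ are linear forms vanishing on this tangent space. Hence on $\mathbf C-1$ they agree with polynomials having no terms of degree less than $2$. Applying a $K$-linear projection $\bar K\to K$ to the coefficients gives a polynomial map $q$ over $K$ that works for $g\in F$. By continuity it works for $g\in\Ft$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{subsec:last}

Choose a $K$-basis of each $W_i$, let $L_i$ be its span over $\hat R$, and put
\[
M=L_1\oplus L_2\oplus L_3\subseteq M_n(\hat K).
\]
Clearing denominators, choose $0\neq b\in I$ such that $b\hat A$, $bMM$ and $b\hat AM\hat A$ lie in $M$, and such that $bq$ has coefficients in $R$ in our basis. Take $u,v,c_1,c_2$ from Proposition \ref{prop:scalars}, and set $c=c_1$. Then $c\in I$ and
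\begin{equation}\label{eq:bounds}
\hat A,\ MM,\ \hat AM\hat A,\ \Omega*M\subseteq c^{-1}M,\qquad q(c^jM)\subseteq c^{2j-1}M\quad(j\geq0).
\end{equation}
Define
\[
M_j=c_1^jL_1\oplus c_2^jL_2\oplus c_2^jL_3,\qquad\text{so that}\qquad c^{2j}M\subseteq c_2^jM\subseteq M_j\subseteq c^jM.
\]
We have $c^{2j-4}/c_2^{j+2}=v^{j-6}/u^8$ and $c_2^j/c^{j+3}=u^{j-3}/v^3$. As $\sqrt{uR}=\sqrt{vR}$, there is $j_0\geq2$ such that
\begin{equation}\label{eq:errors}
c^{2j-4}M\subseteq M_{j+2}\qquad\text{and}\qquad c_2^jc^{-1}L_1\subseteq M_{j+2}\qquad(j\geq j_0).
\end{equation}

\begin{defn}
For $j\geq j_0$ define the sets
\[
P_j=\{g\in\Ft:\partial(g)\in M_j\},\qquad P_j^0=\{h\in P_j:\hat\rho(h)\in1+c^{j-2}M\}.
\]
For $g\in P_j$ write
\begin{equation}\label{eq:components}
\partial(g)=c_1^ja_1+c_2^ja_2+a_3,\qquad a_i\in L_i.
\end{equation}
The \underline{leading term} $\lt_j(g)$ is the class of $(a_1,a_2)$ in
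\[
\bar L=L_1/c_1L_1\oplus L_2/c_2L_2.
\]
\end{defn}

By Lemma \ref{lem:tangent}, (\ref{eq:bounds}) and (\ref{eq:errors}), we have $a_3\in c^{2j-1}M\subseteq M_{j+2}$. Hence $\lt_j(g)=0$ if and only if $g\in P_{j+1}$.

Let $\hat S$ be the $\fs$-adic completion of $S$. By Part 1 of Proposition \ref{prop:scalars}, it is a Noetherian subring of $\hat R\times\hat R$, over which $\hat R\times\hat R$ is finite. So $\bar L$ is a Noetherian $\hat S$-module under the componentwise action.

\begin{lem}\label{lem:add}
If $h\in P_j^0$ and $g\in P_j$, then $hg\in P_j$ and $\lt_j(hg)=\lt_j(h)+\lt_j(g)$.
\end{lem}

\begin{proof}
We omit $\hat\rho$ from the notation. The identity $[hg,z]=h[g,z]h^{-1}[h,z]$ gives
\[
\partial(hg)-\partial(h)-\partial(g)=\bigl((h-1)\partial(g)-\partial(g)(h-1)\bigr)h^{-1}+h\partial(g)h^{-1}\partial(h).
\]
By (\ref{eq:bounds}), the right hand side lies in $c^{2j-4}M$, which is contained in $M_{j+2}$.
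\end{proof}

\begin{lem}\label{lem:step}
If $g\in P_j$ and $s\in\hat S$, there is $h\in P_{j+1}^0$ with
\[
\lt_{j+1}(h)=s\cdot\lt_j(g)\qquad\text{and}\qquad\deg(h)\geq\deg(g)+1.
\]
\end{lem}

\begin{proof}
Write $s=(s_1,s_2)=\sum_{k\geq0}s^{(k)}$ with $s^{(k)}\in\fs^k$. Realize $(c_1,c_2)s^{(k)}$ by an element of $\ff^k$, and let $\beta\in\Omega$ be the sum of these elements. By continuity, (\ref{eq:realize}) holds for $\beta$ and the pair $(c_1s_1,c_2s_2)$, with $\hat K\otimes W_i$ in place of $W_i$.

Put $h=\varphi_\beta([g,z])$. Then $\deg(h)\geq\deg([g,z])\geq\deg(g)+1$. The ideal $J=\hat A\,\partial(g)\hat A$ satisfies $J\subseteq c^{j-1}M$ and $J^2\subseteq c^{2j-3}M$. By Lemma \ref{lem:linear}, $\hat\rho(h)\in1+c^{j-1}M$, and modulo $J^2$ we have
\[
\partial(h)\equiv(1-z)*(\hat\rho(h)-1)\equiv(1-z)\beta*\partial(g).
\]
Substitute (\ref{eq:components}). By (\ref{eq:realize}) and (\ref{eq:bounds}),
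\begin{align*}
(1-z)\beta*a_1&=c_1s_1a_1,\\
(1-z)\beta*a_2&\in c_2s_2a_2+c^{-1}L_1,\\
(1-z)\beta*a_3&\in c^{2j-2}M.
\end{align*}
Now (\ref{eq:errors}) gives
\[
\partial(h)\in c_1^{j+1}s_1a_1+c_2^{j+1}s_2a_2+M_{j+2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $\Sigma\subseteq\bar L$ be the $\hat S$-submodule generated by all the $\lt_j(g)$, for $j\geq j_0$ and $g\in P_j$. As $\bar L$ is Noetherian, $\Sigma$ is generated by finitely many of them, say $\lt_{j_1}(g_1),\dots,\lt_{j_r}(g_r)$. Fix $\kappa_0>\max(j_0,j_1,\dots,j_r)$.

Let $j\geq\kappa_0$ and $g\in P_j$, and write
\[
-\lt_j(g)=\sum_{i=1}^r\lambda_i\lt_{j_i}(g_i),\qquad\lambda_i\in\hat S.
\]
Starting from $g_i$, apply Lemma \ref{lem:step} a total of $j-j_i$ times, once with $s=\lambda_i$ and otherwise with $s=1$. This gives an element of $P_j^0$, of degree greater than $j-\kappa_0$, whose leading term is $\lambda_i\lt_{j_i}(g_i)$. Multiply $g$ on the left by these $r$ elements in turn. By Lemma \ref{lem:add}, the result has leading term zero. We have thus found $h_j\in\Ft$ with
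\[
\deg(h_j)>j-\kappa_0\qquad\text{and}\qquad h_jg\in P_{j+1}.
\]

Repeating this, we obtain $h_k$ for all $k\geq j$, with $\deg(h_k)>k-\kappa_0$ and $h_k\cdots h_jg\in P_{k+1}$. The products $h_k\cdots h_j$ converge to an element $h\in\Ft$ with $\deg(h)>j-\kappa_0$. Since $M_k\subseteq I^kM$, continuity gives $\partial(hg)=0$. As $\rho$ is strongly faithful, $hg$ commutes with $z$, and so $[g,z]=[h^{-1},z]$. Therefore
\[
g\in P_j,\ j\geq\kappa_0\quad\Longrightarrow\quad\deg([g,z])>j-\kappa_0.
\]

Finally, put $\kappa=\kappa_0+1$, and let $\hat\rho(g)\in1+c^{2j}\hat A$. If $j\leq\kappa$ there is nothing to prove. Otherwise
\[
\partial(g)\in c^{2j}\hat A\subseteq c^{2j-1}M\subseteq M_{j-1},
\]
so $g\in P_{j-1}$ and $\deg([g,z])\geq j-\kappa$.
\end{proof}

This completes the proofs of Theorems \ref{thm:adic} and \ref{thm:main}.

\section{Some remarks regarding other kinds of linearity}\label{sec:remarks}

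\subsection{Rings with a polynomial identity}

Matrix rings can be replaced by arbitrary PI-rings.

\begin{cor}
Let $f$ be a multilinear polynomial over $\Z$ with a coefficient equal to $1$. There is $1\neq w\in\Ft$ with the following property. If $\Delta$ is an inverse limit of finite rings of $p$-power order that satisfy $f$, then $w$ is a pro-$p$ identity of every closed pro-$p$ subgroup of $\Delta^\times$.
\end{cor}

\begin{proof}
Let $U\subseteq\Z\langle x,y\rangle$ be the ideal generated by the values of $f$. Let $V$ be the homogeneous ideal of identities of generic $d\times d$ matrices over $\Z$, where $d=\deg f$. By the theorems of Kaplansky and Posner \cite{Ro}, every prime ideal containing $U$ contains $V$. The prime radical of a finitely generated PI-ring is nilpotent \cite{Br}, so $V^k\subseteq U$ for some $k$.

By Theorem \ref{thm:adic} and Lemma \ref{lem:free}, the $k$-th term of the lower central series of $\ker\pi_d$ contains an element $w\neq1$. The homogeneous components of $w-1$ lie in $V^k$, so they vanish on every ring satisfying $f$. Now evaluate $w$ in the finite quotients of $\Delta$, as in the proof of Theorem \ref{thm:main}.
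\end{proof}

\subsection{Analytic groups and Golod--Shafarevich groups}

Let $\Delta$ be a commutative complete Noetherian local ring with finite residue field of characteristic $p$. A \underline{$\Delta$-standard group} is the set of $e$-tuples of elements of the maximal ideal, multiplied by a formal group law over $\Delta$ (see \cite{LShalev}).

\begin{cor}
\begin{enumerate}
\item Every $\Delta$-standard group satisfies a pro-$p$ identity.
\item A Golod--Shafarevich pro-$p$ group has no faithful continuous representation over a commutative profinite ring.
\end{enumerate}
\end{cor}

\begin{proof}
Part 1 rests on the known fact that such a group is linear modulo a central subgroup (compare \cite{Ja}), whose proof we recall. Let $\zeta$ be an $e$-tuple of variables. Conjugation gives a continuous representation on the free module $\Delta[[\zeta]]/(\zeta)^k$. The coefficients of $g\zeta g^{-1}-\zeta$ are power series in $g$, and finitely many of them generate the same ideal of $\Delta[[g]]$ as all of them. So for large $k$ the kernel is central. If $w$ is the identity of Theorem \ref{thm:main} for this representation, then $\deg(w)\geq2$, and $[w,X]\neq1$ is an identity of the group.

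Part 2 follows from Corollary \ref{cor:main} and Zelmanov's theorem \cite{Ze00} that a Golod--Shafarevich pro-$p$ group contains a non-abelian free pro-$p$ group.
\end{proof}

\subsection{What remains open}

Our proof does not exhibit $w$, and gives no bound for $\deg(w)$ in terms of $d$. The minimal component of any $w\in\ker\pi_d$ is a Lie identity of $\mathfrak{gl}_d(\mathbb{Q})$. We do not know whether every homogeneous Lie identity in two variables has a non-zero multiple that arises in this way.

We have also used continuity throughout. The stronger conjecture that $\hat F_p$ is not linear even as an abstract group (\cite[Conjecture 3]{LS}, see also \cite[Problem 14.40]{KN}) is proved in \cite{LS} for $d=2$. We do not settle it for $d\geq3$.

\end{document}
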